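\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\newcommand{\be}{\mathbf e}
\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\de}{\partial}
\newcommand{\D}{\operatorname{Dir}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\res}{\mathbin{\llcorner}}
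\def\a#1{\left\llbracket{#1}\right\rrbracket}

\title[Anisotropic minimizers at multiplicity two]{Isolated singularities of anisotropic minimizing surfaces in $\R^4$ at multiplicity two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider two-dimensional integral currents in $\R^4$ which minimize a smooth parametric integrand close to the area. We prove that their singular points of multiplicity two are isolated, as in the theorem of Almgren and Chang. The required closeness does not depend on the current. The same method shows that two-valued maps of the plane into the plane which minimize one of Mattila's energies close to the Dirichlet integral have isolated singularities.
\end{abstract}

\maketitle

\section{Introduction}
Almgren proved in \cite{Alm} that the interior singular set of an area-minimizing current has codimension at least two. For two-dimensional currents, Chang \cite{Chang} showed that it is discrete (see also \cite{DSS}). The difficult points are those where several sheets come together. There the current is compared with a multiple valued function minimizing the Dirichlet energy, and the monotonicity of the frequency prevents the sheets from having a contact of infinite order.

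Much less is known for other elliptic integrands. In codimension one the sheets can be ordered and studied one at a time \cite{SSA}. In higher codimension the classical theory gives regularity near flat points of multiplicity one, and hence on a dense open set \cite{Alm68,Fed,SS}. It does not bound the singular set near a point of multiplicity two. The usual tools are missing: the monotonicity formula for the mass is special to the area \cite{All} (see \cite{DR} for a recent account), and no monotone frequency is known.

The corresponding theory of multiple valued functions was started by Mattila \cite{Mat}. He proved the existence of $Q$-valued minimizers for elliptic quadratic energies and showed that, in the plane, they are H\"older continuous and regular on a dense open set. De Lellis, Focardi and Spadaro \cite{DFS} then characterized the lower semicontinuous $Q$-valued functionals. Spadaro later asked for classes of such functionals whose minimizers are partially regular (see \cite{Les}).

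In this paper we obtain the optimal regularity in the first case where branching occurs: dimension two, codimension two and multiplicity two. The integrand is any element of a fixed neighborhood of the area or, respectively, of the Dirichlet energy.

\subsection{Minimizing currents}
Let $\mathbb G$ be the manifold of unit simple $2$-vectors of $\R^4$. An \emph{integrand} is a positive function $F\in C^\infty(\mathbb G)$, not necessarily even, which we extend to simple vectors by homogeneity. The energy of an integer rectifiable $2$-current is
\[
\mathbf F(T)=\int F(\vec T)\,d\|T\|,
\]
so that $F=1$ gives the mass $\bM$. We write $\bB_r(p)$ for the balls of $\R^4$.

\begin{definition}
A locally integral $2$-current $T$ without boundary in an open set $\Omega\subset\R^4$ is \emph{$F$-minimizing} if $\mathbf F(T\res E)\le\mathbf F(S)$ for every Borel set $E\Subset\Omega$ and every compactly supported integer rectifiable $S$ with $\de S=\de(T\res E)$. A point of $\spt T$ is \emph{regular} if, near it, $T$ is an integer multiple of a smooth embedded surface. Otherwise it is \emph{singular}.
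\end{definition}

\begin{theorem}\label{t:main}
For every $\Theta<3$ there is $\eps>0$ with the following property. Assume that $\|F-1\|_{C^3(\mathbb G)}\le\eps$, that $T$ is $F$-minimizing in $\bB_r(p)$ and that
\[
\|T\|(\bB_r(p))\le\Theta\,\pi r^2 .
\]
Then $p$ is not an accumulation point of singular points. If $p$ is singular, a neighborhood of $p$ in $\spt T$ consists of one topological disc, or of two discs meeting only at $p$. Away from $p$ these discs are smooth and have multiplicity one.
\end{theorem}

Thus every singular point of lower density less than $\Theta$ is isolated. Taking $\Theta=2.8$ we also find an absolute constant $\eps$ such that, if $\|T\|(\bB_1)\le\frac52\pi$, then $T$ has finitely many singular points in $\bB_{1/20}$. The complex curves $y^2=x^j$, $j\geq 2$, show that isolated singularities do occur.

\subsection{Two-valued minimizers}
We refer to \cite{DS1} for the space $\cA_2(\R^2)$ of unordered pairs and its Sobolev functions, and we identify $\R^2$ with $\C$. A two-valued function is \emph{symmetric} if it has the form $\a{v}+\a{-v}$. We denote it simply by $v$; the quantities $|v|$, $|Dv|$ and $v^2\in\C$ are well defined.

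\begin{definition}
A symmetric $v$ of class $W^{1,2}_{loc}$ on $\Omega\subset\C$ is a \emph{$K$-quasiminimizer} if
\[
\int_B|Dv|^2\le K\int_B|Dg|^2
\]
for every disc $B\Subset\Omega$ and every symmetric $g$ with the same trace on $\de B$.
\end{definition}

\begin{theorem}\label{t:quasi}
There is an absolute constant $K>1$ such that every $K$-quasiminimizer $v$ on a connected open set $\Omega\subset\C$, with values in $\cA_2(\R^2)$, is continuous and either vanishes identically or has only isolated zeros of finite order.
\end{theorem}

Here a zero $x$ has finite order if $|v(z)|/|z-x|^N$ is unbounded near $x$ for some $N$.

\begin{corol}\label{c:mattila}
There is $\eps>0$ with the following property. Let $\Omega\subset\R^2$ be a bounded domain and let $f:\Omega\times\R^{2\times2}\to\R$ be measurable in $x$ and $C^2$ in $P$, with $f(\cdot,0)\in L^1$, $D_Pf(\cdot,0)\in L^2$ and
\[
(1-\eps)\,\mathrm{Id}\le D_P^2f\le(1+\eps)\,\mathrm{Id}.
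\]
Let $u\in W^{1,2}(\Omega,\cA_2(\R^2))$ minimize $\int\sum_if(x,Du_i)$ for its boundary values. Then either $u$ is twice a single valued minimizer or, off a set without accumulation points in $\Omega$, it is locally the sum of two single valued minimizers whose difference is continuous and never zero.
\end{corol}

In particular, for Mattila's energies $\int\sum_i\langle A\,Du_i,Du_i\rangle$ with $A$ close to the identity, these minimizers are real analytic outside a discrete set.

\begin{remark}
The dimension of the target matters in Theorem \ref{t:quasi}. If $V:\Omega\to\C^2$ satisfies $|\bar\de V|\le\kappa|\de V|$ with $\kappa<1$, then $\pm V$ is a quasiminimizer with $K=\frac{1+\kappa^2}{1-\kappa^2}$, because $|\de V|^2-|\bar\de V|^2$ is a null Lagrangian for multiple valued maps as well \cite{DFS}. For every $\kappa>0$ there are such maps with a nontrivial zero of infinite order \cite{Ros,CP}.
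\end{remark}

The main difficulty is that a comparison with the Dirichlet energy controls only frequencies below a threshold which depends on $\eps$, while the frequency of $T$ is not bounded a priori. We therefore work at the scale of one wavelength. Where the distance between the sheets nearly touches a barrier from above, their difference resembles $c_1e^z+c_2e^{\bar z}$ or its homogeneous analogue. Minimality among \emph{two-valued} maps excludes $|c_1|=|c_2|$, so one of the two terms prevails. From that term we build a quasiregular function comparable with the square of the distance. After a quasiconformal change of variables, its logarithm is exactly harmonic near the contact set. The maximum principle then gives a finite order of contact, and the integrality of winding numbers shows that the contact point is isolated.

Quasiconformal changes of variables are the classical route to unique continuation for scalar equations in the plane \cite{AIM}. Our use of winding numbers is related to the positivity of intersections exploited for pseudoholomorphic currents in \cite{RT}. In place of a center manifold we use exact smooth solutions, in the spirit of \cite{BDF}, and we separate slow from fast decay to planes as Krummel and Wickramasekera do for the area \cite{KW}. We do not treat higher multiplicities, nor integrands far from the area, for which even single valued minimizers can be singular in higher codimension \cite{GT}.

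Section \ref{s:dir} contains two lemmas on $\D$-minimizers. In Section \ref{s:uc} we prove the unique continuation principle behind both theorems, and in Section \ref{s:cur} we verify its assumptions for currents. The proofs are completed in Section \ref{s:proofs}. Two standard lemmas are collected in the appendix.

\section{Two-valued functions}\label{s:dir}

\subsection{$\D$-minimizing functions}
A two-valued $u$ can be written as $\a{u_a+v}+\a{u_a-v}$, with $u_a$ single valued and $v$ symmetric. If $u$ is $\D$-minimizing, then $u_a$ is harmonic and $v$ is $\D$-minimizing. From now on, a \emph{minimizer} is a symmetric, locally $\D$-minimizing function from a planar domain to $\cA_2(\C)$. We denote discs by $B_r(x)$ and use the following facts from \cite{DS1}.
\begin{itemize}
\item[(D1)] A minimizer is continuous and its branches are harmonic on $\{v\ne0\}$. Unless $v\equiv0$, its zeros are isolated.
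\item[(D2)] A locally bounded sequence of minimizers has a subsequence which converges locally uniformly to a minimizer.
\item[(D3)] $\Delta|v|^2=2|Dv|^2$, and $\Phi=|\de_1v|^2-|\de_2v|^2-2i\langle\de_1v,\de_2v\rangle$ is holomorphic. These are the outer and inner variation formulas.
\item[(D4)] If $v\not\equiv0$ and $H(r)$ is the mean of $|v|^2$ on $\de B_r$, the frequency $I(r)=rH'(r)/2H(r)$ is nondecreasing. It equals a constant $N$ exactly when $v$ is $N$-homogeneous. If $v(0)=0$, then $I(0^+)>0$.
\end{itemize}

\subsection{Entire minimizers}

\begin{lemma}\label{l:liou}
Let $v\not\equiv0$ be a minimizer on $\C$.
\begin{itemize}
\item[(i)] If $|v|\le C|z|^N$ with $N>0$, then $2N\in\N$ and $v=\pm(c_1z^N+c_2\overline{z^N})$ with $|c_1|\ne|c_2|$.
\item[(ii)] If $|v|\le Ce^{\re z}$, then $v=\pm(c_1e^z+c_2\overline{e^z})$ with $|c_1|\ne|c_2|$.
\item[(iii)] If $|v|\le C\max\{|z|^{3/4},|z|^{5/4}\}$, or if $v(0)=0$ and $|v|\le C(1+|z|^{3/4})$, then $v$ vanishes only at the origin.
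\end{itemize}
\end{lemma}
\begin{proof}
(i) The function $\log H(r)-2N\log r$ is convex in $\log r$ and bounded above, hence constant. So $v$ is $N$-homogeneous, and by (D1) it has no zeros in $\C\setminus\{0\}$. Its harmonic branches have the stated form. They change at most by a sign around the origin, which gives $2N\in\N$. If $|c_1|=|c_2|$, then $v$ vanishes on a ray, contrary to (D1).

(ii) Write $z=s+it$. The first identity in (D3) gives $\int_{B_1(z)}|Dv|^2\le Ce^{2s}$. Hence $|\Phi|\le Ce^{2s}$ and $\Phi=ce^{2z}$ for a constant $c$. Since $\Delta|v|^2=4|\de_sv|^2-2\re\Phi$, we get
\[
\Delta\Big(e^{-2s}|v|^2-\tfrac12\re(ce^{2it})\Big)=4e^{-2s}|\de_sv-v|^2 .
\]
A bounded subharmonic function on $\C$ is constant, so $\de_sv=v$. The zero set of $v$ is then a union of lines, and is empty by (D1). Therefore $v$ has a harmonic branch $e^sg(t)$ on $\C$, with $g''=-g$. This is the stated form, and $|c_1|\ne|c_2|$ because there are no zeros.

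(iii) The bounds give $\frac34\le I\le\frac54$ in the first case and $0<I(0^+)\le I\le\frac34$ in the second. By (D2) and (D4), normalized blow-ups and blow-downs of $v$ subconverge to nonzero homogeneous minimizers of degrees $I(0^+)$ and $I(\infty)$. By (i), both numbers belong to $\frac12\N$. So $I$ is constant, and (i) applies to $v$.
\end{proof}

\subsection{The prevailing holomorphic part}
Suppose that $v$ is a minimizer with $v(0)\ne0$. Near $0$ a branch of $v$ equals $\phi_1+\overline{\phi_2}$, with $\phi_1,\phi_2$ holomorphic. If $|\phi_1'(0)|\ne|\phi_2'(0)|$, let $\phi$ be the one with the larger derivative. If also $\phi''(0)\ne0$, we define near $0$ the holomorphic function
\begin{equation}\label{e:qv}
q_v:=\big((\phi')^2/\phi''\big)^2 .
\end{equation}
It depends neither on the branch nor on the additive constants in $\phi_1,\phi_2$. We set
\[
E_N(z):=(1+z/N)^N,\qquad E_\infty(z):=e^z .
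\]

\begin{lemma}\label{l:model}
There is an absolute constant $\Lambda>0$ such that the following holds for every $A>0$ and every $R$ large enough in terms of $A$. If $N\in[\frac98,\infty]$ and $v$ is a minimizer on $B_R$ with
\[
|v|\le|E_N|+R^{-1},\qquad|v(0)|\ge e^{-A},
\]
then $q_v$ is defined near $0$, and
\begin{equation}\label{e:nondeg}
q_v'(0)\ne0,\qquad\big|\tfrac12\log|q_v(0)|-\log|v(0)|\big|<\Lambda .
\end{equation}
\end{lemma}
\begin{proof}
Call \emph{model} a nonzero entire minimizer of the form $\pm(c_1E_N+c_2\overline{E_N})$, where $N\in\{\frac32,2,\frac52,\dots,\infty\}$. By (D2), the models with $\max\{|c_1|,|c_2|\}=1$ form a compact family. By Lemma \ref{l:liou}, there is $c_0>0$ such that $\big||c_1|-|c_2|\big|\ge c_0$ on this family. For such a model $c_0\le|v(0)|\le2$ and $q_v=(c\,\frac N{N-1}E_N)^2$, with $|c|=1$ and $1\le\frac N{N-1}\le3$. Hence all models satisfy \eqref{e:nondeg} with $\Lambda=\log(4/c_0)$.

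If the lemma fails, there are counterexamples $v_j$ with $R_j\to\infty$ and $N_j\to N\in[\frac98,\infty]$. A subsequence converges to a nonzero entire minimizer with $|v|\le|E_N|$. This is a model by Lemma \ref{l:liou}, applied with center $-N$ if $N$ is finite. Harmonic branches converge smoothly near $0$, so $v_j$ satisfies the conclusion for $j$ large, a contradiction.
\end{proof}

\section{Unique continuation}\label{s:uc}

\subsection{Separations}
A current need not be a graph. We record only the distance between its sheets and, where it makes sense, the square of their half difference.

\begin{definition}\label{d:sep}
A \emph{separation} on an open set $\Omega\subset\C$ is a triple $(d,U,w)$, where $d:\Omega\to[0,\infty)$ is upper semicontinuous, $U\subset\Omega$ is open, and $w:U\to\C\setminus\{0\}$ is continuous with $|w|=d^2$. Its \emph{rescaling} with center $x$, factor $\lambda\in\C\setminus\{0\}$ and height $m>0$ is given by $m^{-1}d(x+\lambda\,\cdot)$ and $m^{-2}w(x+\lambda\,\cdot)$.

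Separations $(d_k,U_k,w_k)$ \emph{converge} to a minimizer $v$ if $d_k\to|v|$ locally uniformly and each compact subset of $\{v\ne0\}$ is eventually contained in $U_k$, with $w_k\to v^2$ uniformly on it.
\end{definition}

Let $(d_k,U_k,w_k)$ be separations on $B_4$ and let $0<\eta_k\to0$. A disc $B_\rho(x)$ is \emph{tame} for the index $k$ if $|x|<1$, $\rho\le1$ and
\begin{equation}\label{e:tame}
\sup_{B_s(x)}d_k\le\eta_k\,s^{9/8}\qquad\text{for every }s\in[\rho,1].
\end{equation}

\begin{propos}\label{p:uc}
Assume that:
\begin{itemize}
\item[(H1)] $d_k(z)\le\eta_k^2|z|^{5/4}$ on $B_4$;
\item[(H2)] whenever, along a subsequence, $B_{\rho_k}(x_k)$ is tame and $d_k\le m_k$ on it, with $m_k>0$, the rescalings with center $x_k$, factor $\rho_k$ and height $m_k$ subconverge on $B_{1/100}$ to a minimizer.
\end{itemize}
Then, for every large $k$, either $d_k$ vanishes near $0$, or $d_k$ has finite order at $0$ and $U_k$ contains a punctured neighborhood of $0$.
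\end{propos}

The proof occupies the rest of this section. We mostly omit the index $k$, and we assume that $d$ does not vanish identically in any neighborhood of $0$. By (H1) we may assume $d\le1$.

\subsection{A quasiconformal change of variables}
Let $A:=2\Lambda+1$. Fix $R\ge10$ as in Lemma \ref{l:model} and so large that
\begin{equation}\label{e:R}
e^{-R/2}+R^{-1}<e^{-A}/4 .
\end{equation}
Set $\theta:=(200R)^{-1}$. Next fix $\kappa\in(0,1)$ so small that every quasiconformal homeomorphism $g$ of $\C$ with $|\bar\de g|\le\kappa|\de g|$, $g(0)=0$ and $g(1)=1$ satisfies
\begin{gather}
|g(z)-z|\le\tfrac12,\quad\big||E_N(g(z))|-|E_N(z)|\big|\le R^{-1}\qquad\text{for }|z|\le100R,\ N\ge1,\label{e:qc1}\\
C^{-1}\min\{|z|^{\frac{25}{24}},|z|^{\frac{24}{25}}\}\le|g(z)|\le C\max\{|z|^{\frac{25}{24}},|z|^{\frac{24}{25}}\}\qquad\text{for }z\in\C.\label{e:qc2}
\end{gather}
This is possible by the compactness and distortion theorems for quasiconformal maps \cite{AIM}, since the functions $|E_N|$, $N\geq 1$, are locally equi-Lipschitz. None of these constants depends on $k$.

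We now imitate \eqref{e:qv}. For $x\in U$ let $\varrho(x)$ be the supremum of the radii $r$ such that $B_r(x)\subset U$ and $\sup_{B_r(x)}d\le2\inf_{B_r(x)}d$. The function $\varrho$ is positive and $1$-Lipschitz. Fix a radial mollifier $\varphi$ supported in $B_{1/2}$ and let $\varphi_r=r^{-2}\varphi(\cdot/r)$. If $V$ is a branch of $\sqrt w$ on $B_{\varrho(x)}(x)$, set
\[
p_j(x):=(V*\de^j\varphi_{\varrho(x)})(x),\qquad\tilde p_j(x):=(\overline V*\de^j\varphi_{\varrho(x)})(x),\qquad j=1,2,
\]
where $\de$ is the complex derivative. Define
\[
q:=\begin{cases}(p_1^2/p_2)^2&\text{where }|p_1|>|\tilde p_1|\text{ and }p_2\ne0,\\
(\tilde p_1^2/\tilde p_2)^2&\text{where }|\tilde p_1|>|p_1|\text{ and }\tilde p_2\ne0.\end{cases}
\]
This function is independent of the branch. It is locally Lipschitz and nonzero on an open subset of $U$, and it transforms like $w$ under rescalings. Let $G$ be the largest open subset of its domain on which
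\begin{equation}\label{e:good}
\big|\tfrac12\log|q|-\log d\big|\le\Lambda\qquad\text{and}\qquad|\bar\de q|\le\kappa|\de q|\quad\text{a.e.}
\end{equation}
Put $\mu=\bar\de q/\de q$ on $G\cap\{\de q\ne0\}$ and $\mu=0$ elsewhere. By the measurable Riemann mapping theorem, there is a quasiconformal homeomorphism $\psi$ of $\C$ with $\bar\de\psi=\mu\,\de\psi$, $\psi(0)=0$ and $\psi(\frac12)=1$. By the Stoilow factorization, $q\circ\psi^{-1}$ is holomorphic on $\psi(G)$; see \cite{AIM} for both results. Moreover $\psi^{-1}(B_1)\subset B_1$ by \eqref{e:qc1}.

For $0<|\zeta|<1$ define
\[
a:=\log d\circ\psi^{-1},\qquad b:=\begin{cases}\frac12\log|q\circ\psi^{-1}|&\text{on }\psi(G),\\ a&\text{elsewhere.}\end{cases}
\]
Then $a\le0$ is upper semicontinuous, $a-\Lambda\le b\le a+\Lambda$, and $b$ is harmonic on $\psi(G)$. For $N\ge1$ and $r\le1$ we write
\[
a_N:=a-N\log|\zeta|,\qquad b_N:=b-N\log|\zeta|,\qquad M_N(r):=\sup_{0<|\zeta|<r}b_N\in(-\infty,\infty].
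\]

\subsection{The contact set}
Given $\zeta\ne0$ and $N\ge1$, let $x=\psi^{-1}(\zeta)$ and define $\lambda$ by $\psi(x+\lambda)=\zeta(1+\frac1N)$. The map
\[
g(z):=N\Big(\frac{\psi(x+\lambda z)}\zeta-1\Big)
\]
fixes $0$ and $1$, so it satisfies \eqref{e:qc1} and \eqref{e:qc2}. From $g(-x/\lambda)=-N$ we obtain
\begin{equation}\label{e:lambda}
|\lambda|\ge C^{-1}N^{-2}|x| .
\end{equation}
Let $D(\zeta,N):=B_{100R|\lambda|}(x)$. When $M_N(r)$ is finite, we call $\zeta$ a \emph{contact point} for $(N,r)$ if
\[
0<|\zeta|\le\theta r\qquad\text{and}\qquad a_N(\zeta)\ge M_N(r)-\Lambda-1 .
\]

\begin{claim}\label{cl:contact}
If $k$ is large, the following holds for all $N\ge\frac98$ and $r\le1$ with $M_N(r)<\infty$: every contact point $\zeta$ for which $D(\zeta,N)$ is tame belongs to $\psi(G)$.
\end{claim}
\begin{proof}
Suppose that, along a subsequence, $(N_k,r_k,\zeta_k)$ are counterexamples. By \eqref{e:qc1} and the choice of $\theta$, the map $\psi$ sends $D(\zeta,N)$ into $B_r$. There $a_N\le M_N(r)+\Lambda$. With $m:=e^{M_N(r)+\Lambda}|\zeta|^N$ we therefore have
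\[
m^{-1}d(x+\lambda z)\le|E_N(g(z))|\le|E_N(z)|+R^{-1}\quad\text{on }B_{100R},\qquad m^{-1}d(x)\ge e^{-A}.
\]
Replace each separation by its rescaling with center $x$, factor $\lambda$ and height $m$. We may assume that $N_k\to N\in[\frac98,\infty]$ and that $\lambda_k/|\lambda_k|$ converges. By (H2), a subsequence converges on $B_R$ to a minimizer $v$ to which Lemma \ref{l:model} applies.

By \eqref{e:R}, we have $|v|<|v(0)|/4$ at the point $-\min\{N,R/2\}$. Hence, for $z$ in a small fixed disc $B$ around $0$ and $k$ large, the radii $\varrho_k(z)$ are bounded away from zero and the discs $B_{\varrho_k(z)}(z)$ lie in a fixed compact subset of $B_R\cap\{v\ne0\}$. On these discs the branches of $\sqrt{w_k}$ converge uniformly to harmonic branches of $v$. For a harmonic $V$ one has $V*\de^j\varphi_r=\de^jV$ for every $r$. Since $\varrho_k$ is $1$-Lipschitz, the chain rule shows that $p_j\to\de^jv$ and $\tilde p_j\to\de^j\bar v$ in $W^{1,\infty}(B)$. After shrinking $B$, we conclude that $q_k\to q_v$ in $W^{1,\infty}(B)$. As $q_v$ is holomorphic and satisfies \eqref{e:nondeg}, condition \eqref{e:good} holds near $0$ for $k$ large. This is a contradiction.
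\end{proof}

We use the claim as follows. Suppose that $D(\zeta,N)$ is tame for all contact points of $(N,r)$. Then
\begin{equation}\label{e:sub}
\sigma:=\max\{b_N-M_N(r)+1,\,0\}\quad\text{is subharmonic on }B_{\theta r},\qquad0\le\sigma\le1.
\end{equation}
Indeed, $\sigma$ is continuous and subharmonic on $\psi(G)$. Any other point of $B_{\theta r}\setminus\{0\}$ is not a contact point, so $\sigma$ vanishes near it by the upper semicontinuity of $a$. Finally, a bounded subharmonic function extends across the origin. Note also that a point $\zeta\in B_{\theta r}\setminus\{0\}$ with $\sigma(\zeta)>0$ lies in $\psi(G)$.

\subsection{The order is finite}

\begin{claim}\label{cl:finite}
If $k$ is large, then $M_N(1)=\infty$ for some $N$.
\end{claim}
\begin{proof}
Suppose not, and set $s_N:=-(M_N(1)+\Lambda)/N$, so that
\begin{equation}\label{e:sN}
a(\zeta)\le N(\log|\zeta|-s_N)\qquad\text{for }0<|\zeta|<1 .
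\end{equation}
Since $a$ is finite at points arbitrarily close to $0$, we have $s_N\to-\infty$. Hence there are arbitrarily large powers $N$ of $4$ such that
\begin{equation}\label{e:record}
s_N-N^{-1/2}\le s_L-L^{-1/2}\qquad\text{for }L=1,4,16,\dots,N.
\end{equation}
Fix such an $N$, and let $\zeta$ satisfy $a_N(\zeta)\ge M_N(1)-\Lambda-1$. Since $a\le0$, we have
\begin{equation}\label{e:inside}
\log|\zeta|\le s_N+A/N<\log(\theta/2),
\end{equation}
provided $N$ is large. We check that $D(\zeta,N)$ is tame.

Let $L\le N/4$ be a power of $4$ and let $|\zeta'/\zeta-1|\le\frac14L^{-1/2}$. By \eqref{e:sN}--\eqref{e:inside},
\[
a(\zeta')\le L\big(A/N+\tfrac14L^{-1/2}+N^{-1/2}-L^{-1/2}\big)\le A-\tfrac14L^{1/2}.
\]
Applying \eqref{e:qc2} to $z\mapsto1-\psi(x-xz)/\zeta$ gives $|\psi/\zeta-1|\le Ct^{1/2}$ on $B_{t|x|}(x)$ for $t\le1$. On this disc we may therefore take $L$ comparable to $\min\{N,1/t\}$, unless $t$ is bounded below by an absolute constant, in which case we use $d\le1$. It follows that
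\[
d\le C\exp(-ct^{-1/4})\quad\text{on }B_{t|x|}(x),\qquad\text{whenever }C^{-1}N^{-2}\le t\le1,
\]
with $c,C$ independent of $k$ and $N$. Write $d=d^{9/10}d^{1/10}$, and use (H1) for the first factor and the last bound for the second. We get $d\le C\eta^{9/5}(t|x|)^{9/8}$ on the same disc. In view of \eqref{e:lambda}, this proves \eqref{e:tame} for $|\lambda|\le s\le|x|$ and $k$ large. For $s\ge|x|$, \eqref{e:tame} follows directly from (H1).

So \eqref{e:sub} holds with $r=1$. By \eqref{e:inside}, $\sigma$ vanishes outside $B_{\theta/2}$, while its supremum is $1$. This contradicts the maximum principle.
\end{proof}

By \eqref{e:qc2}, Claim \ref{cl:finite} says that $d$ has finite order at $0$.

\subsection{The origin is isolated}
From now on $k$ is large and fixed. Let
\[
N_0:=\sup\{N:M_N(1)<\infty\}.
\]
This number is finite by Claim \ref{cl:finite}, and $N_0\ge\frac65$ by (H1) and \eqref{e:qc2}. By (H1) and \eqref{e:lambda}, and because $\frac54>\frac98$, there is $r_0\in(0,1)$ such that $D(\zeta,N)$ is tame whenever $0<|\zeta|\le\theta r_0$ and $N\le N_0$. Thus \eqref{e:sub} holds for all $r\le r_0$ and $N\in[\frac98,N_0]$ for which $M_N(r)$ is finite.

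For $\frac98\le N<N_0$, the maximum principle gives
\[
M_N(r_0)=\sup_{\theta r_0/2\le|\zeta|<r_0}b_N\le\Lambda+N_0\log\frac2{\theta r_0}.
\]
Letting $N\uparrow N_0$ shows that $M_{N_0}(r_0)<\infty$.

Let $\tau>0$ be small. There is $r\le r_0$ with $M_{N_0}(\tau^2\theta r)>M_{N_0}(r)-\frac12$. Otherwise an iteration would give $b_{N_0}\le C+c\log|\zeta|$ with $c>0$, against the definition of $N_0$. Consider the function $\sigma$ of \eqref{e:sub} for the pair $(N_0,r)$, and dilate $B_{\theta r}$ to the unit disc. Then $\sigma>\frac12$ at some point of $B_{\tau^2}$.

If every circle $\de B_t$ with $\tau^2\le t\le\tau$ met $\{\sigma=0\}$, Beurling's projection theorem \cite[Chapter III]{GM} would give $\sigma\le C\tau^{1/2}$ on $B_{\tau^2}$. Hence, for $\tau$ small, $\sigma>0$ on one such circle $\de B_t$. Near this circle $\sigma$ equals $b_{N_0}$ plus a constant. Therefore
\begin{equation}\label{e:mass}
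\frac1{2\pi}\Delta\sigma(B_t)=\frac1{2\pi}\int_{\de B_t}\de_\nu\sigma=\frac j2-N_0,
\end{equation}
where $j\in\mathbb Z$ is the winding number of the holomorphic function $q\circ\psi^{-1}$ along the circle.

The circular means of $\sigma$ are convex and nondecreasing in the logarithm of the radius, and lie in $[0,1]$. So the quantity \eqref{e:mass} lies between $0$ and $1/|\log\tau|$. It also belongs to the discrete set $\frac12\mathbb Z-N_0$. If $\tau$ is small enough, it must be zero. Then $\sigma$ is harmonic on $B_t$ and positive on $\de B_t$, hence positive on $B_t$. Consequently $G$, and with it $U$, contains a punctured neighborhood of $0$. This proves Proposition \ref{p:uc}.\qed

\section{Two-sheeted currents}\label{s:cur}

\subsection{Preliminaries}
We use the following classical facts; see \cite[Chapter 5]{Fed} and \cite{Sim}, and \cite{SS,DuSt} for the uniformity in (F3). Here, and in the sequel, $\|F_k-1\|_{C^3}\to0$ and $T_k$ is $F_k$-minimizing.
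\begin{itemize}
\item[(F1)] If $|F-1|\le\eps<1$, $T$ is $F$-minimizing in $\bB_r(p)$ and $p\in\spt T$, then $\|T\|(\bB_r(p))\ge\frac{1-\eps}{1+\eps}\pi r^2$. This follows from the isoperimetric inequality.
\item[(F2)] If the masses of $T_k$ are locally bounded, a subsequence converges to an area-minimizing current. The mass measures converge weakly and the supports converge locally in the Hausdorff sense.
\item[(F3)] Near a point where the limit has density one, $T_k$ is eventually a smooth surface of multiplicity one, and the convergence is $C^1$.
\item[(F4)] A two-dimensional area-minimizing cone is a sum of planes with integer multiplicities which meet only at the origin.
\end{itemize}

We write points of $\R^4=\C\times\C$ as $(x,y)$, and we set $\mathbf p(x,y)=x$ and $\bC_r(x)=B_r(x)\times\C$. An $F$-minimizing current $T$ in $\bC_r(x_0)$ is \emph{two-sheeted} if it has bounded support and $\mathbf p_\sharp T=2\a{B_r(x_0)}$. Its fibers $T(x):=\{y:(x,y)\in\spt T\}$ are nonempty. The \emph{separation of $T$} is defined as follows: $d(x)=\frac12\operatorname{diam}T(x)$; $U$ is the set of points over a neighborhood of which $T$ is the sum of two disjoint smooth graphs $y_1,y_2$ of slope less than one; and $w=\frac14(y_1-y_2)^2$.

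The energy of the graph of a function $h$ is $\int f(Dh)$ for a smooth $f$. We set $\cM h:=\operatorname{div}Df(Dh)$ and call $h$ a \emph{solution} if $\cM h=0$ and $|Dh|\le\alpha_1$, where $\alpha_1$ is a small absolute constant. Affine maps of small slope are solutions. If $\|F-1\|_{C^3}\le\eps$, then on the unit disc
\begin{equation}\label{e:lip}
\|(\cM-\Delta)g-(\cM-\Delta)g'\|_{L^4}\le C\big(\eps+\|Dg\|_{W^{1,4}}+\|Dg'\|_{W^{1,4}}\big)\|g-g'\|_{W^{2,4}}
\end{equation}
whenever the bracket is small. For $\eps$ and $\alpha_1$ small, the $W^{2,4}$ estimates for the Laplacian and the contraction principle give two more facts.
\begin{itemize}
\item[(E1)] Two solutions on $B_1$ satisfy $\|h-h'\|_{W^{2,4}(B_{1/2})}\le C\|h-h'\|_{L^\infty(B_1)}$.
\item[(E2)] If $\|Dg\|_{W^{1,4}(B_1)}$ is small enough, there is a solution $h$, smooth in $B_1$, with $\|h-g\|_{W^{2,4}(B_1)}\le C\|\cM g\|_{L^4(B_1)}$.
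\end{itemize}

\subsection{Linearization around a solution}
In the next proposition the height $\delta_k$ may be arbitrarily small compared with the slope of $h_k$ and with $F_k-1$.

\begin{propos}\label{p:lin}
Let $T_k$ be two-sheeted in $\bC_1$, with bounded masses. Let $h_k$ be solutions for $F_k$ on $B_1$ with $\|Dh_k\|_\infty\to0$. Assume that $|y-h_k(x)|\le\delta_k$ on $\spt T_k$, where $0<\delta_k\to0$. Then $\mathbf p_\sharp\|T_k\|\to2\mathcal L^2$ locally in total variation. Moreover, along a subsequence, there is a $\D$-minimizing $u:B_{1/2}\to\cA_2(\C)$ such that:
\begin{itemize}
\item[(i)] $\delta_k^{-1}(T_k(x)-h_k(x))\to\{u_1(x),u_2(x)\}$ in the Hausdorff distance, uniformly on $B_{1/2}$;
\item[(ii)] every compact subset of $\{u_1\ne u_2\}$ is eventually contained in $U_k$.
\end{itemize}
\end{propos}
\begin{proof}
Let $S=S_k$ be the image of $T_k$ under $(x,y)\mapsto(x,y-h_k(x))$, and write $\delta=\delta_k$. For a rectifiable current $Y$ set $\be(Y):=\bM(Y)-Y(dx^1\wedge dx^2)$. For $E\subset B_1$ set $\be(E):=\be(S\res(E\times\C))$, which equals $\|S\|(E\times\C)-2|E|$. With $\xi_0=e_1\wedge e_2$, every $2$-vector $\xi$ satisfies
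\begin{equation}\label{e:elem}
|\xi|-\langle\xi,\xi_0\rangle\le C|\xi-\xi_0|^2 .
\end{equation}

\emph{Step 1: quasiminimality of the excess.} The current $S$ minimizes an integrand $1+\tilde F(x,\xi)$, where $\tilde F(x,\cdot)=o(1)$ in $C^2(\mathbb G)$ uniformly in $x$. Let $\omega(x)$ be the combination of $dx^1\wedge dx^2$ and of the forms $dx^i\wedge dy^j$ which agrees with $\tilde F(x,\cdot)$ to first order at $\xi_0\in\mathbb G$. Then
\[
|\tilde F(x,\xi)-\langle\omega(x),\xi\rangle|\le o(1)\,(1-\langle\xi,\xi_0\rangle)\qquad\text{on }\mathbb G .
\]
The coefficients of $dy^j\wedge dx^2$ and $dx^1\wedge dy^j$ in $\omega$ form the $j$-th row of $Df_k(Dh_k)$. So $\omega$ is closed, because $h_k$ is a solution. The energy of a current $Y$ equals $Y(dx^1\wedge dx^2+\omega)+(1+o(1))\be(Y)$, and the first term depends only on $\de Y$. Hence
\begin{equation}\label{e:qmin}
\be(E)\le(1+o(1))\,\be(Y)\qquad\text{if }E\Subset B_1,\quad\spt Y\Subset\bC_1,\quad\de Y=\de(S\res(E\times\C)).
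\end{equation}

\emph{Step 2: the excess is of order $\delta^2$.} Let $r<s<1$, and let $\chi$ be a cut-off with $\chi=0$ on $B_r$ and $\chi=1$ near $\de B_s$. Take for $Y$ the image of $S\res\bC_s$ under $(x,y)\mapsto(x,\chi(x)y)$. It has no excess over $B_r$. By \eqref{e:elem} and \eqref{e:qmin},
\[
\be(B_r)\le C\,\be(B_s\setminus B_r)+C\delta^2(s-r)^{-2}.
\]
Filling the hole and iterating, we get $\be(B_r)\le C_r\delta^2$ for every $r<1$. This proves the convergence of $\mathbf p_\sharp\|T_k\|$.

\emph{Step 3: decay of the excess.} Fix $x\in B_{3/4}$ and let $e(r)=\be(B_r(x))$ for $r\le\frac1{10}$. We show that, for an absolute constant $\gamma\in(0,\frac12)$,
\begin{equation}\label{e:ode}
2\gamma\,e(r)\le r\,e'(r)\qquad\text{for a.e. $r$ such that }e(r)\le r^2 .
\end{equation}
We may assume $e'(r)\le r$. Decompose $\de(S\res\bC_r(x))$, without cancellation, into closed curves $\Gamma_i$ parametrized by arc length. Let $l_i$ be their lengths and $j_i$ the winding numbers of their projections around $x$. If $e_\vartheta$ is the horizontal angular unit vector, the slicing inequality gives
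\[
\epsilon_i:=l_i-2\pi rj_i=\frac12\int|\dot\Gamma_i-e_\vartheta|^2,\qquad\sum_i\epsilon_i\le e'(r)\le r .
\]
Since $\sum_ij_i=2$, it follows that $0\le j_i\le2$ and $l_i\le Cr$. If $j_i=0$, fill $\Gamma_i$ with mass at most $Cl_i^2\le Cr\epsilon_i$. If $j_i>0$, fill it with the cone with vertex $(x,y_i)$, where $y_i$ is the height of a point of $\Gamma_i$. On $\Gamma_i$ we have $|y-y_i|^2\le2l_i\epsilon_i$. By \eqref{e:elem}, the excess of the cone is at most
\[
Cr\int\big(|\dot\Gamma_i-e_\vartheta|^2+r^{-2}|y-y_i|^2\big)\le Cr\epsilon_i .
\]
Now \eqref{e:ode} follows from \eqref{e:qmin}.

Set $\lambda:=\delta^\gamma$ and define $r_*$ by $\delta^2r_*^{2\gamma}=\lambda r_*^2$. Then $r_*=o(\delta)$. If $e(r)\le r^2/4$, then \eqref{e:ode} gives $e(r/2)\le2^{-2\gamma}e(r)$. By induction, starting from Step 2,
\begin{equation}\label{e:morrey}
\be(B_r(x))\le C\delta^2r^{2\gamma}\qquad\text{for }x\in B_{3/4},\quad r_*\le r\le\tfrac1{10}.
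\end{equation}

\emph{Step 4: uniform convergence.} Let $Z\subset B_{2/3}$ be the set where the non-centered maximal function of the measure $\be$ in $B_{8/9}$ is less than $\lambda$. Since $\be(B_{8/9})=o(\lambda)$, the Lipschitz approximation of \cite[Proposition 3.2]{DS3}, which does not require minimality, applies. It gives $u_k:B_{2/3}\to\cA_2(\C)$ with $\operatorname{Lip}(u_k)\le C\lambda^{1/2}$, whose graph coincides with $S$ over $Z$.

Each point of $B_{2/3}\setminus Z$ lies in a disc on which $\be$ has average at least $\lambda/2$. By Step 2 and \eqref{e:morrey}, such a disc has radius at most $Cr_*$. By Vitali's covering lemma, for $B_r(x)\subset B_{2/3}$ and $r\ge r_*$,
\begin{equation}\label{e:bad}
|B_r(x)\setminus Z|+\|S\|\big((B_r(x)\setminus Z)\times\C\big)\le C\lambda^{-1}\delta^2r^{2\gamma}=C(r_*/r)^{2-2\gamma}r^2 .
\end{equation}
The Taylor expansion of the area gives
\begin{equation}\label{e:taylor}
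\int_{E\cap Z}|Du_k|^2\le(2+o(1))\,\be(E).
\end{equation}
Therefore $\int_{B_r(x)}|Du_k|^2\le C\delta^2r^{2\gamma}$ for $r\ge r_*$. The Lipschitz bound gives the same estimate for $r<r_*$. By Morrey's embedding, a subsequence of $u_k/\delta_k$ converges locally uniformly in $B_{2/3}$, with bounded energy, to some $u\in W^{1,2}$.

Comparing \eqref{e:bad} with (F1), we see that every point of $\spt S$ over $B_{3/5}$ is within $Cr_*=o(\delta)$ of the graph of $u_k$. Near a point where $u_1\ne u_2$, the current $T_k$ thus splits into two minimizing currents with disjoint supports. Each of them projects with multiplicity one, since this is true over $Z$. By (F3) they are smooth graphs with small slope. This proves (i) and (ii).

\emph{Step 5: $u$ is minimizing.} Let $g\in W^{1,2}$ agree with $u$ outside $B_{1/2}$. By \eqref{e:bad}, the difference between $S$ and the graph of $u_k$ has mass at most $C\delta^{2-\gamma}$ in $\bC_{2/3}$. Passing to a subsequence, we can choose $r\in(\frac12,\frac35)$ so that the slices of this difference at $\de\bC_r$ have mass at most $C\delta^{2-\gamma}$, and so that Lemma \ref{l:glue} applies. The slices bound currents of mass $C\delta^{4-2\gamma}=o(\delta^2)$. The lemma gives Lipschitz maps $g_k$, equal to $u_k/\delta_k$ near $\de B_r$, with $\limsup\D(g_k,B_r)\le\D(g,B_r)$.

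The boundary of a Lipschitz multiple valued graph is the graph of the boundary values \cite{DS2}. Hence the graph of $\delta_kg_k$, plus the filling of the slice, is admissible in \eqref{e:qmin}. The excess of a two-dimensional graph is at most half of its Dirichlet energy. Using \eqref{e:taylor}, $|B_r\setminus Z|\to0$ and lower semicontinuity, we obtain
\[
\D(u,B_r)\le\liminf_k2\delta_k^{-2}\be(B_r)\le\D(g,B_r).\qedhere
\]
\end{proof}

\subsection{Approximation by solutions}
To apply Proposition \ref{p:lin} at the scale of the separation, we need a solution whose distance from the current is controlled by $d$. We first approximate by planes. A disc $B_s(x_0)$ is \emph{$(\alpha,\beta)$-flat} if $T$ is two-sheeted in $\bC_s(x_0)$, has mass at most $3\pi s^2$ there, and satisfies $|y-\ell(x)|\le\beta s$ on its support for some affine $\ell$ with $|D\ell|\le\alpha$.

\begin{lemma}\label{l:decay}
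There are constants $\vartheta\in(0,\frac14)$, $\alpha_0>0$ and $C_0$ with the following property. If $\|F-1\|_{C^3},\alpha,\beta\le\alpha_0$ and $B_s(x_0)$ is $(\alpha,\beta)$-flat, then $B_{\vartheta s}(x_0)$ is $(\alpha',\beta')$-flat, where
\[
\alpha'=\alpha+C_0\beta,\qquad\beta'=\frac\beta2+\frac{C_0}s\sup_{B_s(x_0)}d .
\]
\end{lemma}
\begin{proof}
Fix $\vartheta$ such that every harmonic map bounded by $1$ on $B_{1/2}$ is within $\vartheta/4$ of its first order Taylor polynomial on $B_\vartheta$. Suppose there are counterexamples on $B_1$ with $\alpha_0=1/k$ and $C_0=k$. The mass bound on $\bC_\vartheta$ holds for $k$ large by Proposition \ref{p:lin}. We must have $k\sup d_k<\beta_k/\vartheta$, since otherwise the same affine map would do. So Proposition \ref{p:lin}, with $h_k=\ell_k$ and $\delta_k=\beta_k$, gives $u=2\a H$ with $H$ harmonic and $|H|\le1$. Adding to $\ell_k$ the first order Taylor polynomial of $\beta_kH$ leads to a contradiction.
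\end{proof}

\begin{propos}\label{p:sep}
Let $T_k$ be two-sheeted in $\bC_4$, with bounded masses, and assume that $|y|\le\eta_k^2|x|^{5/4}$ on $\spt T_k$, where $0<\eta_k\to0$. Then the separations of $T_k$ satisfy {\rm(H1)} and {\rm(H2)}. Moreover, if $k$ is large and $d_k$ vanishes near $0$, then the origin is a regular point of $T_k$.
\end{propos}
\begin{proof}
(H1) is clear. We omit the index $k$. Let $B_\rho(x_0)$ be tame, with $d\le m$ on it and $0<m\le\eta\rho$.

Let $x\in B_{\rho/2}(x_0)$. The disc $B_1(x)$ is $(0,C\eta^2)$-flat for $k$ large, the mass bound coming from Proposition \ref{p:lin}. On $B_s(x)$ we have $d\le m$ if $s\le\rho/2$, and $d\le C\eta s^{9/8}$ if $\rho/2\le s\le1$. For $\tau>0$ small, the sum of $s^{-1}\sup_{B_s(x)}d$ over the radii $s=\vartheta^j\ge m/\tau$ is therefore at most $C(\eta+\tau)$. Iterating Lemma \ref{l:decay}, we find for every $s\in[m/\tau,1]$ an affine $\ell$ such that
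\begin{equation}\label{e:flat}
|D\ell|+s^{-1}\sup_{\spt T\cap\bC_s(x)}|y-\ell|\le C(\eta+\tau),\qquad\|T\|(\bC_s(x))\le Cs^2 .
\end{equation}

Let $\delta(x,s)$ be the infimum of $\sup_{\spt T\cap\bC_s(x)}|y-h|$ over all solutions $h$ on $B_s(x)$.

\begin{claim}\label{cl:glue}
There are constants $\tau$ and $C_1$ such that, for $k$ large, $s\ge m/\tau$ and $B_{5s}(x)\subset B_{\rho/2}(x_0)$,
\[
\delta(x,s)\le\tfrac12\hat\delta+C_1m,\qquad\text{where}\quad\hat\delta:=\sup_{|x'-x|\le4s}\delta(x',s/4).
\]
\end{claim}

To prove the claim, rescale so that $x=0$ and $s=1$, and put $\delta':=\hat\delta+m$. By \eqref{e:flat} on $B_5$, we have $\delta'\le C(\eta+\tau)$. Cover $\overline B_4$ by a fixed finite family of discs $B_{1/8}(x_i)$ with $|x_i|\le4$, and let $(\chi_i)$ be a subordinate partition of unity. Choose solutions $h_i$ on $B_{1/4}(x_i)$ with $|y-h_i|\le\delta'$ on the support. Then $|h_i-h_j|\le2\delta'$ on the overlaps, and $|h_i-\ell|\le C(\eta+\tau)$. By (E1) and \eqref{e:lip}, the function $g=\sum_i\chi_ih_i$ satisfies
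\[
\|Dg\|_{W^{1,4}(B_4)}\le C(\eta+\tau),\qquad\|\cM g\|_{L^4(B_4)}\le C\delta'.
\]
By (E2) there is a solution $h$ on $B_4$ with $\|Dh\|_{W^{1,4}}\le C(\eta+\tau)$ and $|y-h|\le C\delta'$ on the support. In particular $\delta(0,1)\le C\delta'$.

Suppose that the claim fails for $\tau=1/j$ and $C_1=j$, with indices $k_j\to\infty$. Then $m=o(\delta')$. Proposition \ref{p:lin}, applied on $B_4$, gives a harmonic map $H$ on $B_2$ such that $|y-h-\delta'H|=o(\delta')$ on the support over $B_2$. By \eqref{e:lip}, $\|\cM(h+\delta'H)\|_{L^4(B_1)}=o(\delta')$. Then (E2) yields $\delta(0,1)=o(\delta')=o(\hat\delta)$, a contradiction. The claim follows.

Now iterate the claim, starting from $(x_0,\rho/20)$. All the discs involved stay in $B_{\rho/2}(x_0)$. We stop at the first radius below $m/\tau$, where $\delta\le Cm$ by \eqref{e:flat}. Summing the geometric series gives
\begin{equation}\label{e:center}
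\delta(x_0,\rho/20)\le Cm .
\end{equation}
Let $h$ be a solution which realizes this bound. At the radius $\rho/20$ we may use \eqref{e:flat} with $20\eta$ in place of $\tau$. Together with (E1), this gives $|Dh|\le C\eta$ on $B_{\rho/40}(x_0)$. So Proposition \ref{p:lin} applies on this disc, rescaled to $B_1$, with height $Cm/\rho\to0$. Its conclusions say that the separations, rescaled with factor $\rho$ and height $m$, subconverge on $B_{1/100}$ to a constant multiple of the symmetric part of $u$. This is (H2) when $m_k\le\eta_k\rho_k$. In general, apply it with $m=\min\{m_k,\eta_k\rho_k\}$ and multiply by a subsequential limit of $m/m_k$.

Finally, suppose that $d=0$ on a disc $B_\rho$, $\rho\le1$. This disc is tame by (H1), and \eqref{e:center} holds for arbitrarily small $m$. By (E1), the support over $B_{\rho/40}$ is the graph of a smooth solution. The origin is then regular by the constancy theorem.
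\end{proof}

\section{Isolated singularities}\label{s:proofs}

\subsection{Slow decay}
Proposition \ref{p:uc} deals with points of order at least $\frac54$. For the others we use an elementary lemma. Let $\beta_k:(0,1]\to(0,\infty)$ be nondecreasing. We say that a function $\omega$ is a \emph{bound along $r_k\to0$} if
\[
\limsup_k\frac{\beta_k(tr_k)}{\beta_k(r_k)}\le\omega(t)\qquad\text{for every }t>0 .
\]

\begin{lemma}\label{l:slow}
Let $\gamma>0$, and assume that $2t^\gamma$ is not a bound along any $r_k\to0$, for any subsequence. Then there is $C$ such that, for $k$ large and $r$ small in terms of $k$, the inequality
\[
\beta_k(s)\le C(s/r)^\gamma\beta_k(r)
\]
holds for all $s\le r$ if $s^{-\gamma}\beta_k(s)$ is bounded, and for all $s\in[r,1]$ if it is unbounded.
\end{lemma}
\begin{proof}
Let $g(s)=s^{-\gamma}\beta_k(s)$. By assumption there is $L>1$ such that, for $k\ge L$ and $s_0\le1/L$, some $s\in[s_0/L,Ls_0]$ satisfies $g(s)>2g(s_0)$.

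If $g$ is bounded and $r\le1/L$, pick $s_0\le r$ with $2g(s_0)\ge\sup_{(0,r]}g$. Then $Ls_0>r$, and so $g(s_0)\le L^\gamma g(r)$. If $g$ is unbounded, pick $s_0\in[r/L,1]$ with $2g(s_0)\ge\sup_{[r/L,1]}g$. For $r$ small we have $s_0\le1/L$. This forces $s_0<r$, and again $g(s_0)\le L^\gamma g(r)$.
\end{proof}

\subsection{Proof of Theorem \ref{t:quasi} and Corollary \ref{c:mattila}}
Continuity is part of Lemma \ref{l:comp}. By connectedness, it suffices to show that, for $K$ close to $1$, every zero which is not interior to the zero set is isolated and has finite order. Suppose that $v_k$ are $K_k$-quasiminimizers on $B_4$, with $K_k\to1$, for which this fails at the origin. Set $\beta_k(r)=\sup_{B_r}|v_k|>0$. Up to a subsequence, there are two cases.

Assume first that $r^{-5/4}\beta_k(r)$ is bounded for each $k$. After a dilation and a multiplication by a constant, the separations $(|v_k|,\{v_k\ne0\},v_k^2)$ satisfy (H1) with $\eta_k=1/k$. They satisfy (H2) by Lemma \ref{l:comp}. This contradicts Proposition \ref{p:uc}.

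Assume now that $r^{-5/4}\beta_k(r)$ is unbounded for each $k$. The order is then finite, so zeros accumulate at the origin. If $\omega$ is a bound along $r_k$, Lemma \ref{l:comp} shows that $v_k(r_k\,\cdot)/\beta_k(r_k)$ subconverges to a nonzero entire minimizer $v$ with $v(0)=0$ and $|v(z)|\le\omega(|z|)$. By Lemma \ref{l:liou}(i), the assumption of Lemma \ref{l:slow} holds for $\gamma=\frac34$ and $\gamma=\frac54$. Choose $r_k$ very small and such that $v_k$ has a zero on $\de B_{r_k}$. According to whether $r^{-3/4}\beta_k(r)$ is bounded or not, $C\max\{t^{3/4},t^{5/4}\}$ or $C(1+t^{3/4})$ is a bound along a subsequence. The limit $v$ has a zero on $\de B_1$, contrary to Lemma \ref{l:liou}(iii). This proves Theorem \ref{t:quasi}.

For the corollary, write $u=\a{u_a+v}+\a{u_a-v}$. The quantity
\[
f(x,Du_a+P)+f(x,Du_a-P)-2f(x,Du_a)
\]
lies between $(1-\eps)|P|^2$ and $(1+\eps)|P|^2$. Comparing $u$ with maps which have the same average shows that $v$ is a $\frac{1+\eps}{1-\eps}$-quasiminimizer. Theorem \ref{t:quasi} applies if $\eps$ is small. Near a point where $v\ne0$, the maps $u_a\pm v$ are single valued and each of them is minimizing.\qed

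\subsection{Proof of Theorem \ref{t:main}}
We may assume $2<\Theta<3$, $p=0$ and $r=1$. The singular set is closed, so we may also assume that $0$ is singular. Call a point of $\spt T\setminus\{0\}$ \emph{ordinary} if it is regular with multiplicity one and is not a critical point of the distance from $0$ on $\spt T$.

We show that, for $\eps$ small, all points of the support in a punctured ball are ordinary. Suppose that $T_k$ are counterexamples, with $\|F_k-1\|_{C^3}\to0$. Denote by $T_{k,r}$ the dilation of $T_k$ by the factor $1/r$.

\emph{Step 1: blow-ups are cones of density two.} There is $c>0$ such that, for $k$ large, if the mass ratio $\|T_k\|(\bB_r)/\pi r^2$ is at most $\Theta$ at a radius $r\le1$, then it is at most $\Theta$ at some radius in $[cr,r/2]$. Otherwise (F2) and the monotonicity formula would give an area-minimizing cone of density $\Theta$, contrary to (F4).

It follows that, for any $r_k\to0$, a subsequence of $T_{k,r_k}$ converges to an area-minimizing current in $\R^4$ whose density at infinity is at most $\Theta$. By (F4), this density is at most $2$. The density at the origin is a positive integer, and it is not $1$, by (F3). So the limit is a cone of density two: a double plane, or two planes which meet only at $0$.

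\emph{Step 2: blow-up of the height.} Let
\[
\beta_k(r):=\min_\Pi\ \sup_{\spt T_k\cap\bB_r}\dist(\cdot,\Pi),
\]
where $\Pi$ ranges over the planes through $0$. Then $0<\beta_k(r)\le r$, because $0$ is singular. Let $\omega$ be a bound along $r_k\to0$, with $\omega(t)\le C(1+t^{5/4})$. If $T_{k,r_k}$ converges to two distinct planes, then $\beta_k(tr_k)/\beta_k(r_k)\to t$.

Suppose instead that the limit is a double plane, so that $\delta_k:=\beta_k(r_k)/r_k\to0$. Rotate so that an optimal plane for $\beta_k(r_k)$ is $\{y=0\}$, positively oriented by the limit. For each $t$ and $k$ large, $T_{k,r_k}\res(B_t\times B_1)$ is two-sheeted. Since its fibers are nonempty, an optimal plane for $\beta_k(tr_k)$ is the graph of a linear map of norm at most $C_t\delta_k$. We can thus apply Proposition \ref{p:lin} with $h_k=0$ on larger and larger discs. We obtain an entire $\D$-minimizing $u=\a{u_a+v}+\a{u_a-v}$ and linear maps $L_t$ such that
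\[
|u_i-L_t|\le\omega(t)\quad\text{on }B_{t/2},\qquad\text{and hence}\qquad|v(z)|\le\omega(2|z|).
\]
The harmonic map $u_a$ is affine, by the growth of $\omega$. If $v\equiv0$, then $u_a$ is linear, because $0\in\spt T_k$. The graph of $\delta_ku_a$ would then contradict the optimality of $\{y=0\}$. So $v\not\equiv0$.

In both cases $2t^\gamma$ cannot be a bound for $\gamma=\frac34$ or $\gamma=\frac54$. In the second case this follows from Lemma \ref{l:liou}(i). So Lemma \ref{l:slow} applies with both exponents. Up to a subsequence, one of the next two steps applies.

\emph{Step 3: $r^{-5/4}\beta_k(r)$ is unbounded for each $k$.} Note that $r^{-3/4}\beta_k(r)$ is bounded. Choose $r_k$ very small and such that $\spt T_k\cap\de\bB_{r_k}$ contains a point which is not ordinary. By Lemma \ref{l:slow}, $C\max\{t^{3/4},t^{5/4}\}$ is a bound along $r_k$. If the limit consists of two distinct planes, all points of $\spt T_k\cap\de\bB_{r_k}$ are eventually ordinary by (F3). If it is a double plane, then $v\ne0$ on $\de B_1$ by Lemma \ref{l:liou}(iii), and Proposition \ref{p:lin}(ii) gives the same conclusion. Here we use that a point $(x,y)$ with $|y|<|x|$ on a graph of slope less than one is not critical for the distance from $0$. This is a contradiction.

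\emph{Step 4: $r^{-5/4}\beta_k(r)$ is bounded for each $k$.} By Step 1, for $k$ large and $r$ small, $\spt T_{k,r}$ is close in $\bB_1$ to a union of planes. Hence optimal planes at the radii $r$ and $r/2$ differ by at most $C\beta_k(r)/r$. As $r\to0$ they converge to a plane $\Pi_k$, and $\dist(\cdot,\Pi_k)\le C_k|\cdot|^{5/4}$ on the support near $0$. Rotate $\Pi_k$ to $\{y=0\}$ and choose $r_k$ very small. By Step 1, with a suitable choice of the rotation, the currents $T_{k,r_k}\res(B_4\times B_1)$ satisfy the assumptions of Proposition \ref{p:sep}. Since $0$ is singular, $d_k$ does not vanish near $0$. By Proposition \ref{p:uc}, $U_k$ contains a punctured disc. So all points near $0$ are ordinary, which is again a contradiction.

\emph{Conclusion.} For $\eps$ small, the origin is thus an isolated singular point. In a small punctured ball the distance from $0$ is a proper submersion on $\spt T$. The support there is a finite union of disjoint smooth annuli, and each of them becomes a topological disc when the origin is added. Each annulus carries an $F$-minimizing current without boundary in the ball, since a flat $1$-chain supported at a point is zero. By Step 1, the mass ratio of $T$ is at most $\Theta$ at arbitrarily small radii. By (F1), the number of annuli is at most $\frac{1+\eps}{1-\eps}\Theta$, which is less than $3$ for $\eps$ small.\qed

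\appendix
\section{Gluing and compactness}
The two lemmas below are variants of arguments in \cite{DS1} and \cite{Mat}.

\begin{lemma}\label{l:glue}
Let $u_k\to u$ in $L^2(B_R,\cA_2(\C))$ with bounded energies, and let $g\in W^{1,2}$ agree with $u$ outside $B_{r_0}$, where $r_0<R$. Along a subsequence, for all but countably many $r\in(r_0,R)$ there are maps $g_k$ on $B_r$, equal to $u_k$ near $\de B_r$, such that $\limsup_k\D(g_k,B_r)\le\D(g,B_r)$. They can be taken Lipschitz if the $u_k$ are Lipschitz, and symmetric if the $u_k$ are symmetric.
\end{lemma}
\begin{proof}
Assume that $|Du_k|^2\mathcal L^2$ converges weakly to a measure $\nu$, and let $\nu(\de B_r)=0$. Let $\boldsymbol\xi$ be the biLipschitz embedding of $\cA_2(\C)$ in a Euclidean space, and let $\boldsymbol\rho$ be a Lipschitz left inverse of it, defined on the whole space. Take Lipschitz maps $g^k$ with $\boldsymbol\xi(g^k)\to\boldsymbol\xi(g)$ in $W^{1,2}$ and $\D(g^k,B_r)\to\D(g,B_r)$. All these objects are constructed in \cite{DS1}. For a cut-off $\chi\in C_c^\infty(B_r)$ with $\chi=1$ on $B_{r-t}$, set
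\[
g_k=\boldsymbol\rho\big(\chi\,\boldsymbol\xi(g^k)+(1-\chi)\,\boldsymbol\xi(u_k)\big).
\]
If $r-t>r_0$, the terms containing $D\chi$ tend to zero in $L^2$. Hence $\limsup_k\D(g_k,B_r)\le\D(g,B_r)+C\nu(\overline B_r\setminus B_{r-t})$. Now let $t\to0$ slowly. In the symmetric case subtract the average of $g_k$, which does not increase the energy.
\end{proof}

\begin{lemma}\label{l:comp}
Quasiminimizers are continuous. If $v_k$ is a locally bounded sequence of $K_k$-quasiminimizers with $K_k\to1$, a subsequence converges locally uniformly to a minimizer.
\end{lemma}
\begin{proof}
Let $e(r)=\int_{B_r(x)}|Dv|^2$. If the trace of $v$ on $\de B_r(x)$ has a continuous single valued branch, compare $v$ with its harmonic extension. Otherwise $|v|^2\le Cre'(r)$ on this circle, and we compare with the one-homogeneous extension. In both cases $e(r)\le CKre'(r)$ for a.e.\ $r$. By Morrey's embedding, $v$ is H\"older continuous, with a local seminorm controlled by $K$ and the energy.

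Comparing $v$ with $\chi v$ and filling the hole, as in Step 2 of the proof of Proposition \ref{p:lin}, bounds the energy locally in terms of $\sup|v|$. So a subsequence of $v_k$ converges locally uniformly, with locally bounded energies. By Lemma \ref{l:glue} and lower semicontinuity, the limit minimizes the energy among symmetric maps, and hence among all two-valued maps.
\end{proof}

\begin{thebibliography}{99}

\bibitem{All} W.~K. Allard, \emph{A characterization of the area integrand}, Symposia Mathematica XIV, Academic Press, 1974.

\bibitem{Alm68} F.~J. Almgren, Jr., \emph{Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure}, Ann. of Math. 87 (1968).

\bibitem{Alm} F.~J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem{AIM} K. Astala, T. Iwaniec and G. Martin, \emph{Elliptic partial differential equations and quasiconformal mappings in the plane}, Princeton University Press, 2009.

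\bibitem{BDF} C. Brena, C. De Lellis and F. Franceschini, \emph{$C^\infty$ rectifiability of stationary integral varifolds}, preprint, 2025.

\bibitem{Chang} S.~X. Chang, \emph{Two-dimensional area minimizing integral currents are classical minimal surfaces}, J. Amer. Math. Soc. 1 (1988).

\bibitem{CP} A. Coffman and Y. Pan, \emph{Smooth counterexamples to strong unique continuation for a Beltrami system in $\C^2$}, arXiv:1102.2462.

\bibitem{DFS} C. De Lellis, M. Focardi and E. Spadaro, \emph{Lower semicontinuous functionals for Almgren's multiple valued functions}, arXiv:0910.5879.

\bibitem{DS1} C. De Lellis and E. Spadaro, \emph{$Q$-valued functions revisited}, Mem. Amer. Math. Soc. 211 (2011), no.~991.

\bibitem{DS2} C. De Lellis and E. Spadaro, \emph{Multiple valued functions and integral currents}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 14 (2015).

\bibitem{DS3} C. De Lellis and E. Spadaro, \emph{Regularity of area minimizing currents I: gradient $L^p$ estimates}, Geom. Funct. Anal. 24 (2014); arXiv:1306.1195.

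\bibitem{DSS} C. De Lellis, E. Spadaro and L. Spolaor, \emph{Regularity theory for $2$-dimensional almost minimal currents III: blowup}, arXiv:1508.05510.

\bibitem{DR} A. De Rosa, \emph{Lectures on existence and regularity of anisotropic minimal surfaces}, arXiv:2608.10275.

\bibitem{DuSt} F. Duzaar and K. Steffen, \emph{Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals}, J. Reine Angew. Math. 546 (2002).

\bibitem{Fed} H. Federer, \emph{Geometric measure theory}, Springer, 1969.

\bibitem{GM} J.~B. Garnett and D.~E. Marshall, \emph{Harmonic measure}, Cambridge University Press, 2005.

\bibitem{GT} A. Guerra and R. Tione, \emph{A singular minimizer of a smooth strongly polyconvex functional in two dimensions}, arXiv:2609.32404.

\bibitem{KW} B. Krummel and N. Wickramasekera, \emph{Analysis of singularities of area minimizing currents, Part I: planar frequency, branch points of rapid decay, and weak locally uniform approximation}, preprint.

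\bibitem{Les} M. Lesniak, \emph{Equivalence of uniform polyconvexity and Almgren uniform ellipticity for Lipschitz $Q$-graph test pairs}, arXiv:2603.20788.

\bibitem{Mat} P. Mattila, \emph{Lower semicontinuity, existence and regularity theorems for elliptic variational integrals of multiple valued functions}, Trans. Amer. Math. Soc. 280 (1983).

\bibitem{RT} T. Rivi\`ere and G. Tian, \emph{The singular set of $1$-$1$ integral currents}, Ann. of Math. 169 (2009).

\bibitem{Ros} J.-P. Rosay, \emph{Uniqueness in rough almost complex structures, and differential inequalities}, Ann. Inst. Fourier 60 (2010).

\bibitem{SS} R. Schoen and L. Simon, \emph{A new proof of the regularity theorem for rectifiable currents which minimize parametric elliptic functionals}, Indiana Univ. Math. J. 31 (1982).

\bibitem{SSA} R. Schoen, L. Simon and F.~J. Almgren, Jr., \emph{Regularity and singularity estimates on hypersurfaces minimizing parametric elliptic variational integrals}, Acta Math. 139 (1977).

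\bibitem{Sim} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\end{thebibliography}
\end{document}
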